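\documentclass[12pt]{amsart}
\usepackage[margin=20mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\DeclareMathOperator{\e}{e}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Nm}{N}
\newcommand{\norm}[1]{\left\| #1 \right\|}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{A Chebotarev density theorem for digital sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the sum of digits of a prime $p$, or of any polynomial value $P(p)$, is equidistributed in residue classes when the Frobenius class of $p$ in an arbitrary Galois extension is prescribed, and that every automatic sequence is orthogonal along the primes to every irreducible Artin character of degree at least $2$.
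Both results follow from a prime number theorem and a M\"obius orthogonality theorem, with power saving, for digital functions of arbitrary polynomials on a number field.
\end{abstract}

\maketitle

\section{Introduction}
Gelfond's problems~\cite{G} ask whether the base-$b$ sum-of-digits function $s_b$ remains equidistributed modulo $m$, where $\gcd(m,b-1)=1$, along the primes and along polynomial sequences.
Mauduit and Rivat proved this for squares~\cite{MR09} and for primes~\cite{MR10}, and M\"ullner~\cite{M} extended the result on primes to \emph{automatic sequences}, that is, sequences computed from the digits by a finite automaton.

Drmota, Mauduit, Rivat and Spiegelhofer~\cite{DMRS} began to combine the two problems. They showed that $\sum_{n<N}\mu(n)g(n^2)=o(N)$ for strongly $b$-multiplicative $g$ of modulus $1$, and they left open the corresponding sum over primes.
Drmota and Rivat~\cite{DR} treated that sum for large prime bases.
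Polynomials of higher degree were handled in large bases in~\cite{DMR}, and cubes in base $2$ by Spiegelhofer~\cite{S23}.
M\"ullner and Shubin~\cite{MS} recently proved a prime number theorem in several bases at once. They also report a preprint that claims a full solution of Gelfond's problem on polynomials in one variable. We have not seen that preprint, and we claim no priority for the case of one variable over $\Q$, although our proof covers it.

In this paper we ask whether the digits of a prime carry any information on its splitting in a number field.
If $E/\Q$ is abelian, the Frobenius element of $p$ is given by a congruence, so an automaton can compute it.
If $E/\Q$ is not abelian, no congruence describes the splitting. We show that no automaton does either, even approximately.

Correlations of Frobenius classes with linear phases and with nilsequences were estimated by Kane~\cite{K} and by Frei, K\"onig and Tinkov\'a~\cite{FKT}.
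Drappeau and Hanna~\cite{DH} studied the digits of prime elements of a number field in a numeration system of that field.
We know of no earlier result on the ordinary digits of primes in a general Frobenius class.
The difficulty is that one has to sum a digital function over the values of a \emph{norm form}, whose degree and number of variables are arbitrarily large. This is so even for the digits of $p$ itself.

\subsection{Notation}
The letter $p$ denotes a prime and $\pi(x)$ counts the primes up to $x$.
We write $\N=\{0,1,2,\ldots\}$, $[T]=\{0,\ldots,T-1\}$, $\e(x)=\exp(2\pi i x)$ and $\norm{x}=\min_{n\in\Z}|x-n|$.
The base $b\ge2$ is fixed, and $\varepsilon_j(n)=\lfloor n/b^j\rfloor\bmod b$.
A sequence $f$ on $\N$ is extended to $\Z$ by $f(-n)=f(n)$.

Throughout, $E/\Q$ is a finite Galois extension with group $G$, and $\Frob_p\subseteq G$ is the Frobenius class of $p$. Ramified primes are omitted from sums involving $\Frob_p$.
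For a number field $K$ we denote by $\Nm$ the norm, and by $\Lambda_K$ and $\mu_K$ the von Mangoldt and M\"obius functions on ideals.
Distances between probability laws are taken in total variation.

\subsection{Main Results}
Our first result says that the sum of digits is independent of the Frobenius class.

\begin{theorem}\label{Th1}
Let $\mathcal C$ be a conjugacy class of $G$, let $P\in\Z[x]$ be non-constant, and let $\gcd(m,b-1)=1$. There is $\eta>0$ such that for every integer $a$
\[
\#\{p\le x:\Frob_p=\mathcal C,\ s_b(P(p))\equiv a \bmod m\}
=\frac1m\,\#\{p\le x:\Frob_p=\mathcal C\}+O(x^{1-\eta}).
\]
\end{theorem}

For example, this applies to the primes modulo which a given polynomial has a given number of roots, and to the primes for which Ramanujan's $\tau(p)$ lies in a given residue class.
A general automatic sequence can detect congruences, and hence the abelian part of the Frobenius class. It detects nothing more.

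\begin{theorem}\label{Th2}
Let $\chi$ be an irreducible character of $G$ of degree at least $2$. For every complex valued automatic sequence $a$ and every non-constant $P\in\Z[x]$ we have
\[
\sum_{p\le x}\chi(\Frob_p)\,a(P(p))=o(\pi(x)).
\]
\end{theorem}

\begin{corollary}
Suppose that a finite automaton reading the digits of $p$ decides whether $p$ splits completely in $E$, for all primes outside a set of relative density zero. Then $E/\Q$ is abelian.
\end{corollary}

Indeed, for this automaton and $P(x)=x$ the sum in Theorem~\ref{Th2} is asymptotic to $\chi(1)\pi(x)/|G|$, so every irreducible character has degree $1$.

Both theorems are derived from a result on number fields. It concerns the \emph{uniform digital sequences} defined in Section~\ref{sec:digital}. These include the Thue--Morse and Rudin--Shapiro sequences with values $\pm1$, and all non-periodic strongly $b$-multiplicative functions of modulus $1$.

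\begin{theorem}\label{Th3}
Let $K$ be a number field of degree $k$ and $\mathfrak c$ a non-zero integral ideal. Let $\mathcal R\subseteq K\otimes\R$ be a bounded set whose boundary is covered by finitely many Lipschitz images of $[0,1]^{k-1}$. Let $P:\mathfrak c\to\Z$ be a non-constant polynomial with integer coefficients in the coordinates given by a $\Z$-basis of $\mathfrak c$, and let $f$ be a uniform digital sequence. There is $\eta>0$ such that, uniformly for real linear forms $\ell$,
\[
\sum_{0\ne\alpha\in\mathfrak c\cap X\mathcal R}\Lambda_K(\alpha\mathfrak c^{-1})f(P(\alpha))\e(\ell(\alpha))\ll X^{k-\eta}.
\]
The same bound holds with $\mu_K$ in place of $\Lambda_K$.
\end{theorem}

The sums considered in~\cite{DMRS,DR} correspond to $K=\Q$ and $P(\alpha)=\alpha^2$.
Theorems~\ref{Th1} and~\ref{Th2} use only polynomials in the norm, but other choices are also of interest.
For $p\equiv1\bmod4$ the elliptic curve $y^2=x^3-x$ has $\Nm(\varpi-1)$ points over $\mathbb F_p$, where $\Nm\varpi=p$ and $\varpi\equiv1\bmod(2+2i)$, and for $p\equiv3\bmod 4$ it has $p+1$ points~\cite[Chapter~18]{IR}. By Theorem~\ref{Th3}, the sum of digits of the number of points is equidistributed modulo $m$ whenever $\gcd(m,b-1)=1$.

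The exponents $\eta$ that we obtain are extremely small. The method does not reach the Sato--Tate angles of curves without complex multiplication.

\subsection{Uniform Digital Sequences}\label{sec:digital}
Given square matrices $M_0,\ldots,M_{b-1}$, put
\[
M^{(L)}(n)=M_{\varepsilon_{L-1}(n)}\cdots M_{\varepsilon_0(n)}\qquad(n\in\Z).
\]
This function has period $b^L$.
We call $f:\N\to\C$ \emph{digital} if it is bounded and there are such matrices, a row $\mathbf u$ and a column $\mathbf v$ with
\begin{equation}\label{eq:rep}
f(n)=\mathbf u\,M^{(L)}(n)\,\mathbf v\qquad(L\ge0,\ 0\le n<b^L).
\end{equation}
These are the bounded $b$-regular sequences of Allouche and Shallit~\cite{AS}. They include the $b$-automatic sequences, and the strongly $b$-multiplicative functions of modulus $1$, for which the matrices have size~$1$.

For $t\ge2$ the Gowers norm of a finitely supported $\psi:\Z\to\C$ is defined by
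\[
\norm{\psi}_{U^t}^{2^t}=\sum_{n,h_1,\ldots,h_t\in\Z}\Delta_{h_1}\cdots\Delta_{h_t}\psi(n),
\qquad \Delta_h\psi(n)=\psi(n+h)\overline{\psi(n)}.
\]
We call $f$ \emph{uniform} if for every $t\ge2$ there is $c>0$ with $\|f1_{[N]}\|_{U^t}\ll N^{(t+1)/2^t-c}$.
Fan and Konieczny~\cite{FK} proved that every non-periodic strongly $b$-multiplicative function of modulus $1$ is uniform. This includes $\e(js_b(n)/m)$ when $m\nmid j(b-1)$; see~\cite[Proposition~1]{DMRS}.
Byszewski, Konieczny and M\"ullner~\cite{BKM} proved uniformity for all automatic sequences that are orthogonal to periodic sequences.

\begin{proposition}\label{prp:digital}
For a digital sequence $f$, the matrices in~\eqref{eq:rep} can be chosen so that the entries of all $M^{(L)}(n)$ are uniformly bounded and, if $f$ is uniform, so that the following hold.
\begin{enumerate}
\item[(i)] For every $t\ge2$ there is $c>0$ with the following property. Let $T=b^w$, let $\phi$ be an entry of $M^{(2w)}$, and let $F_1,\ldots,F_t$ be functions on $[T]^t$ bounded by $1$, where $F_l$ does not depend on $z_l$. Then, uniformly for $x\in\Z$,
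\[
\sum_{\bz\in[T]^t}\phi\bigl(x\pm(z_1+\cdots+z_t)\bigr)F_1(\bz)\cdots F_t(\bz)\ll T^{t-c}.
\]
\item[(ii)] There is $c>0$ such that $\sum_{n\in I}f(n)\e(\theta n)\ll|I|^{1-c}$ for all intervals $I\subseteq\Z$ and all real $\theta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take matrices of minimal size. Then the columns $M^{(L)}(n)\mathbf v$ span the whole space, since otherwise we could restrict to their span. The same holds for the rows $\mathbf uM^{(L)}(n)$.
Hence each entry of $M^{(w)}(z)$, $z\in[T]$, is a linear combination of the values $f(Ab^{w+l}+zb^l+B)$, where the coefficients and the finitely many triples $(A,B,l)$ do not depend on $w$ or $z$. This proves boundedness.

The Gowers norm is invariant under translation, reflection, dilation of the support and multiplication by $\e(\theta n)$. In particular it does not increase under restriction to a residue class. Thus, if $f$ is uniform, every entry $\psi$ of $M^{(w)}1_{[T]}$ satisfies
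\begin{equation}\label{eq:entry}
\norm{\psi}_{U^t}\ll T^{(t+1)/2^t-c}.
\end{equation}
On an interval $aT+[T]$, the function $\phi$ is a combination of translates of such entries with bounded coefficients. So is $f$, if $a\ge0$.

In (i) only $O(1)$ such intervals occur. We embed them in a cyclic group of order $\asymp T$ and apply the Cauchy--Schwarz inequality once in each variable. This removes the $F_l$ and bounds the sum by $O(T^{t-(t+1)/2^t}\max_\psi\norm\psi_{U^t})$.
For (ii) we may assume $I\subseteq\N$. We cut $I$ into intervals $aT+[T]$ with $T\asymp|I|^{1/2}$ and $O(T)$ further points, and we use~\eqref{eq:entry} together with $\sum_z\psi(z)\e(\theta z)\ll T^{1/4}\norm\psi_{U^2}$.
\end{proof}

\subsection{Plan of the Proofs}
Theorem~\ref{Th3} is reduced by Vaughan's identity to sums of type I and type II. Both are covered by the following estimate.

\begin{theorem}\label{Th4}
Let $f_1,f_2$ be digital sequences, with $f_1$ uniform, and let $m\ge1$, $d\ge2$, $D\ge1$. There is $\eta>0$ with the following property. Let $\mathcal B\subseteq\Z^m$ be a translate of $[N]^m$, and let $R_1,R_2\in\Z[x_1,\ldots,x_m]$ have degree at most $d$ and satisfy $|R_1|,|R_2|\le N^D$ on $\mathcal B$. Suppose that some monomial of degree $d$ divisible by $x_1$ occurs in $R_1$ with a non-zero coefficient of modulus at most $N^{1/100}$, and does not occur in $R_2$. Then, with $\bx$ running over $\mathcal B$,
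\[
\sum_{x_2,\ldots,x_m}\ \sup_{\theta\in\R}\Bigl|\sum_{x_1}f_1(R_1(\bx))f_2(R_2(\bx))\e(\theta x_1)\Bigr|\ll N^{m-\eta}.
\]
The implied constant depends only on $b,f_1,f_2,m,d,D$.
\end{theorem}

We follow an idea that Spiegelhofer~\cite{S20} introduced for linear polynomials. One finds steps $h_1,\ldots,h_t$ such that every block of digits, apart from one window, is unchanged by one of the steps. The Cauchy--Schwarz inequality then leaves a Gowers norm of the window.

For non-linear polynomials the mixed terms $h_ih_j\cdots$ prevent a direct choice of the steps. In Section~\ref{sec:boxes} we remove these terms by repeatedly splitting one step into many multiples of it. The procedure is in the spirit of Birch's diagonalization of forms~\cite{B}. A random dilation at each stage keeps the linear coefficients away from rationals with small denominator.
Theorem~\ref{Th4} is proved in Section~\ref{sec:poly}, and Theorems~\ref{Th1}--\ref{Th3} in Section~\ref{sec:primes}.

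\section{Linearization on boxes}\label{sec:boxes}
We need two classical facts. The first is Weyl's inequality in the form of~\cite[Proposition~4.3 and Theorem~8.6]{GT}, which we use only for equal side lengths.

\begin{lemma}\label{lem:weyl}
For $d,m\ge1$ there is $C\ge1$ such that the following holds for $0<\delta\le1/2$. If the real polynomial $\sum_{\bj}\theta_{\bj}\bx^{\bj}$ has degree at most $d$ and the mean of $\e(\sum_{\bj}\theta_{\bj}\bx^{\bj})$ over $\{1,\ldots,N\}^m$ has modulus at least $\delta$, then there is an integer $1\le q\le\delta^{-C}$ with $\norm{q\theta_{\bj}}\le\delta^{-C}N^{-|\bj|}$ for all $\bj\ne0$.
\end{lemma}

The second is due to Dirichlet and Vinogradov for $\tau=1$, and follows in general by iteration; see~\cite{Ba}.

\begin{lemma}\label{lem:small}
For $d,\tau\ge1$ there is $\sigma\in(0,1]$ such that for all $1\le s\le d$, $U\ge1$ and real $\theta_1,\ldots,\theta_\tau$ some integer $1\le u\le U$ satisfies $\max_j\norm{u^s\theta_j}\ll_{d,\tau} U^{-\sigma}$.
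\end{lemma}

We also use the Fej\'er kernel $\Phi_M(x)=|M^{-1}\sum_{n\in[M]}\e(nx)|^2$. Its frequencies lie in $(-M,M)$, its coefficients are non-negative with sum $1$, and its mean is $1/M$. Moreover,
\begin{equation}\label{eq:fejer}
\sum_{a\in[M]}\Phi_M(x-a/M)=1,\qquad \Phi_M(x)\ge\frac13\quad\text{for }\norm x\le\frac1{2M}.
\end{equation}
A real number $\theta$ is called \emph{$X$-generic} if $\norm{q\theta}\ge X^{-3}$ for all integers $1\le q\le X$.

In the rest of this section, $d\ge2$ is fixed, $H$ is a large integer, $\mathcal I$ is an interval of at least $H^7$ integers, and $\Gamma$ is a set of real polynomials of degree less than $d$. We assume that
\begin{equation}\label{eq:generic}
\text{for each $\gamma\in\Gamma$, the number $\gamma(n)$ is $H$-generic for all but at most $|\mathcal I|/H$ values $n\in\mathcal I$.}
\end{equation}

A \emph{box} of dimension $t$ and integer scale $X$ is a random vector $(n_0,h_1,\ldots,h_t)$ of integers, taking finitely many values, with all $h_i\ge1$. We write
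\[
n(\by)=n_0+y_1h_1+\cdots+y_th_t.
\]
The points of the box are the $n(\by)$ with $\by\in[X^6]^t$. Its \emph{random point} $n$ is obtained by choosing $\by$ uniformly and independently of the box. The box is \emph{admissible} if
\begin{enumerate}
\item[(A1)] the law of $n$ is within $O(1/X)$ of the uniform law on $\mathcal I$;
\item[(A2)] for each $\gamma\in\Gamma$ and each $i$, the number $\gamma(n)h_i$ is $X$-generic with probability $1-O(1/X)$;
\item[(A3)] $h_iX^6\le H^6$ for all $i$.
\end{enumerate}
Put $A=6d+1$. For a real polynomial $S$ of degree at most $d$, let $S[\bj]$ be the coefficient of $\by^{\bj}$ in $S(n(\by))$. We say that $S$ has \emph{order $s$ in direction $i$} if, for every value of the box,
\[
\norm{S[\bj]}\ll X^{-A}\qquad\text{whenever }|\bj|\ge2\text{ and }j_i\ge s.
\]
Every $S$ has order $d+1$. Our aim is to reach order $1$. The implied constants in these definitions will change at each step of the construction, but there will be only boundedly many steps.

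We record how orders behave under substitution. Suppose that $S$ has order $s$ in direction $i$, and replace each of $y_1,\ldots,y_t$ by an affine function, with integer coefficients $O(X^6)$, of its own set of new variables. Consider a monomial of total degree at least $2$ that has degree at least $s$ in the variables replacing $y_i$. Its coefficient is an integer combination of the $S[\bj]$ with $|\bj|\ge2$ and $j_i\ge s$, with multipliers $O(X^{6d})$. Hence
\begin{equation}\label{eq:subst}
\text{the coefficient of such a monomial is $O(1/X)$ modulo $1$.}
\end{equation}

The next lemma is the main step. It is essential that $\kappa$ does not depend on $J$.

\begin{lemma}\label{lem:split}
For each $t$ there is $\kappa=\kappa(d,t)\in(0,1)$ with the following property. Suppose we are given an admissible box of dimension $t$ and large scale $X$, an integer $1\le s\le d$, and polynomials $S_1,\ldots,S_J$ of order $s+1$ in direction $1$. Then there is an admissible box of scale $Y=\lfloor X^\kappa\rfloor$, in which direction $1$ is replaced by $J$ new directions, such that
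\begin{enumerate}
\item[(a)] $aS_l$ has order $s$ in the $l$-th new direction, for all integers $|a|\le Y$;
\item[(b)] all orders in the directions $2,\ldots,t$ are preserved;
\item[(c)] a polynomial of order $1$ in every direction keeps this property.
\end{enumerate}
The new implied constants depend only on $d,t,J$ and the old ones.
\end{lemma}

\begin{proof}
Let $\tau=(d+1)^t$. Take $\sigma$ from Lemma~\ref{lem:small} and $C$ from Lemma~\ref{lem:weyl} with $m=1$, and put $c=1/(2C)$. We set
\[
U=X^{c/(2\tau(d+1))},\qquad M=\lceil U^{d+1}\rceil,\qquad V=\lceil U^2\rceil,\qquad Y=\lfloor U^{\sigma/(A+1)}\rfloor .
\]
Then $Y^7\le U$, $V\le X^{1/2}$ and $M^\tau\ll X^{c/2}$.

\emph{The construction.}
Let $n'=n(\by')$ be the random point of the given box. Choose $r\in\{1,\ldots,X^4\}$ and $v\in[V]$ uniformly and independently.
Let $\theta_{l,\bj}$ be the coefficient of $\by^{\bj}$ in $S_l(n(\by'+\by))$, and consider the vector
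\[
\Theta_l=\bigl(r^{|\bj|}\theta_{l,\bj}\bigr)_{j_1=s,\ 2\le|\bj|\le d}
\]
in a torus of dimension at most $\tau$. Partition this torus into the cubes $\mathcal Q$ of side $1/M$ whose centres have coordinates in $M^{-1}\Z$.
Applying Lemma~\ref{lem:small} to the centre of $\mathcal Q$, we fix $1\le u(\mathcal Q)\le U$ such that all coordinates of $u(\mathcal Q)^s\Theta$ are $O(U^{-\sigma})$ modulo $1$ for every $\Theta\in\mathcal Q$.
Put $u_l=u(\mathcal Q)$, where $\mathcal Q$ contains $\Theta_l$. Note that $u_l$ does not depend on $v$.
The new box is
\begin{equation}\label{eq:newbox}
n'+rh_1(v+u_1z_1+\cdots+u_Jz_J)+r(y_2h_2+\cdots+y_th_t),
\end{equation}
with variables $z_1,\ldots,z_J,y_2,\ldots,y_t\in[Y^6]$. It satisfies (A3), since $X^4UY^6\le X^6$.

\emph{The orders.}
The new box arises from the old one by a substitution of the kind considered in~\eqref{eq:subst}. This gives (b) and (c).
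For (a), take a monomial of degree at least $2$ that is divisible by $z_l^s$. If its degree in $z_1,\ldots,z_J$ exceeds $s$, its coefficient in $S_l$ is $O(1/X)$ modulo $1$ by~\eqref{eq:subst}.
Otherwise it equals $z_l^sy_2^{j_2}\cdots y_t^{j_t}$. With $\bj=(s,j_2,\ldots,j_t)$, its coefficient is then $u_l^sr^{|\bj|}\theta_{l,\bj}$ plus terms coming from the shift by $rh_1v$. These terms form an integer combination of the $S_l[\bj']$ with $j_1'>s$, with multipliers $O(X^{6d})$.
In both cases the coefficient is $O(U^{-\sigma}+X^{-1})=O(Y^{-A-1})$ modulo $1$, which proves (a).

\emph{Property} (A1).
Condition on everything except $v$. Then $v+\sum_lu_lz_l$ and $v$ have laws within $O(JUY^6/V)=O(1/Y)$ of each other. In verifying (A1) and (A2) we may therefore replace the random point~\eqref{eq:newbox} by
\[
n^\circ=n'+r(vh_1+y_2h_2+\cdots+y_th_t),
\]
while keeping the new steps $ru_lh_1$ and $rh_i$.
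The point $n^\circ$ is obtained from $n'$ by shifting $\by'$ by an independent vector of size $O(X^5)$. Its law is thus within $O(1/X)$ of the law of $n'$, and (A1) follows.

\emph{Property} (A2).
Fix $\gamma\in\Gamma$ and a new step $ru_lh_1$. Condition on the old box and on $\by',v,y_2,\ldots,y_t$, so that only $r$ is random. Discarding an event of probability $O(1/X)$, we may assume that $\gamma(n')h_1$ is $X$-generic.
The function $\varphi(r)=\gamma(n^\circ)rh_1$ is a polynomial in $r$ of degree at most $d$, with linear coefficient $\gamma(n')h_1$.

Let $1\le q\le Y$ and $M'=\lfloor Y^3/2\rfloor$. Let $\Phi_{\mathcal Q}$ be the product of the kernels $\Phi_M$ over all coordinates, translated to the centre of $\mathcal Q$. By~\eqref{eq:fejer},
\begin{equation}\label{eq:prob}
\mathbb P\bigl(\norm{qu_l\varphi(r)}<Y^{-3}\bigr)\le3^{\tau+1}\sum_{\mathcal Q}\mathbb E\Bigl[\Phi_{\mathcal Q}(\Theta_l)\,\Phi_{M'}\bigl(qu(\mathcal Q)\varphi(r)\bigr)\Bigr].
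\end{equation}
Since $\sum_{\mathcal Q}\Phi_{\mathcal Q}=1$, the constant term of $\Phi_{M'}$ contributes $O(Y^{-3})$.
Expanding the rest gives Weyl sums in $r$. The coordinates of $\Theta_l$ are monomials in $r$ of degree at least $2$. So each of these sums has linear coefficient $q'\gamma(n')h_1$, where $0<|q'|\le Y^4U\le X^{1/2}$.
If one of them had mean of modulus at least $X^{-c}$, Lemma~\ref{lem:weyl} would give $1\le q''\le X^{1/2}$ with $\norm{q''q'\gamma(n')h_1}\le X^{-7/2}$, contrary to genericity.
Hence~\eqref{eq:prob} is $O(Y^{-3}+M^\tau X^{-c})=O(Y^{-3})$. Summing over $q$ proves (A2) for this step. The steps $rh_i$ with $i\ge2$ are treated in the same way, with $h_i$ in place of $h_1$ and $1$ in place of $u_l$ and $u(\mathcal Q)$.
\end{proof}

Iteration gives the main result of this section.

\begin{proposition}\label{prp:box}
Let $D\ge1$ be fixed, let $R_1,R_2$ be real polynomials of degree at most $d$, and let $\lambda_*\in\N$. Assume~\eqref{eq:generic}. For large $H$ there is an admissible box of dimension $O(1)$ and scale $X\in[H^{c_0},H]$ such that
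\begin{enumerate}
\item[(i)] $R_1/b^{\lambda_*}$ has order $1$ in every direction;
\item[(ii)] each $R_\nu/b^\lambda$ with $\nu\in\{1,2\}$ and $1\le\lambda\le(D+1)\log_bH$ has order $1$ in some direction.
\end{enumerate}
Here $c_0>0$ and all constants depend only on $b,d,D$.
\end{proposition}

\begin{proof}
Start with the box of dimension $1$ and scale $H$ in which $n_0$ is uniform on $\mathcal I$ and $h_1=1$. It is admissible by~\eqref{eq:generic}.
Apply Lemma~\ref{lem:split} with $J=1$ and $S_1=R_1/b^{\lambda_*}$ for $s=d,d-1,\ldots,1$. This gives (i), which is preserved from now on.

Call a set of polynomials $R_\nu/b^\lambda$ with fixed $\nu$ and consecutive $\lambda$ a \emph{run}. We keep an assignment of the polynomials in (ii) to the directions, and a label for each direction, such that each polynomial has in its direction the order given by the label. At first the only direction has label $d+1$ and carries two runs.

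Suppose that the current box has bounded dimension $t$ and scale $X$ with $\log X\gg\log H$, and that some direction has label $s+1\ge2$. Put $Y=\lfloor X^{\kappa(d,t)}\rfloor$. Cut the runs of this direction into $J=O(1)$ runs of at most $1+\log_bY$ members each. Let $S_l$ be the member of the $l$-th run with the largest $\lambda$. The other members have the form $aS_l$ with integers $a\le Y$. Lemma~\ref{lem:split} thus replaces our direction by $J$ directions with label $s$, each carrying one run, and leaves the other labels valid.

In the first round we treat the direction with label $d+1$. In the next round we treat, one after another, all directions with label $d$, and so on. By induction, every round consists of boundedly many steps, the dimension stays bounded, and $\log X\gg\log H$. After $d$ rounds all labels equal~$1$.
\end{proof}

\section{Proof of Theorem~\ref{Th4}}\label{sec:poly}
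The linear coefficients are adjusted by the following form of Kronecker's theorem.

\begin{lemma}\label{lem:kron}
Let $1/\delta\ge2$ and $X\ge2/\delta$ be integers. Suppose that the real numbers $\theta,\theta'$ satisfy $\norm{\xi\theta+\xi'\theta'}\ge X^{-3}$ for all integers $|\xi|,|\xi'|\le\delta^{-4}$ with $\xi\ne0$. Then for every real $\rho$ there is an integer $|u|\le X^4$ with $\norm{u\theta-\rho}\le\delta$ and $\norm{u\theta'}\le\delta$.
\end{lemma}

\begin{proof}
The function $W(x)=\max(0,1-\norm x/\delta)$ has non-negative Fourier coefficients with sum $1$, and $\widehat W(0)=\delta$, $\widehat W(\xi)\le1/(\pi^2\delta\xi^2)$.
Let $u$ be the difference of two independent uniform elements of $[X^4]$. Then
\[
\mathbb E\bigl[W(u\theta-\rho)W(u\theta')\bigr]=\sum_{\xi,\xi'}\widehat W(\xi)\widehat W(\xi')\e(-\xi\rho)\,\Phi_{X^4}(\xi\theta+\xi'\theta').
\]
The terms with $\xi=0$ are non-negative and contribute at least $\delta^2$. Among the others, those with $|\xi|,|\xi'|\le\delta^{-4}$ contribute at most $X^{-2}$ in modulus, and the rest at most $\delta^3$. So the expectation is positive.
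\end{proof}

We first prove an estimate in one variable under a Diophantine hypothesis.

\begin{proposition}\label{prp:one}
Let $f_1,f_2,d,D$ be as in Theorem~\ref{Th4}. Let $\mathcal I$ be an interval of at least $H^7$ integers, let $R_1,R_2\in\Z[x]$ have degree at most $d$ and modulus at most $H^D$ on $\mathcal I$, and let $H\le b^{\lambda_*}\le H^D$. Let $\Gamma$ consist of the polynomials
\begin{equation}\label{eq:Gamma}
\frac{\xi R_1'}{b^{\lambda_*}}+\frac{\xi'R_\nu'}{b^\lambda}
\qquad\bigl(\nu\in\{1,2\},\ \ 1\le\lambda\le(D+1)\log_bH,\ \ |\xi|,|\xi'|\le H^{1/4},\ \ \xi\ne0\bigr),
\end{equation}
where we omit the parameters with $\nu=1$ and $\xi b^{-\lambda_*}+\xi'b^{-\lambda}=0$. If~\eqref{eq:generic} holds, then for all real $\theta$
\[
\sum_{n\in\mathcal I}f_1(R_1(n))f_2(R_2(n))\e(\theta n)\ll|\mathcal I|\,H^{-\eta}.
\]
Here $\eta>0$ and the implied constant depend only on $b,f_1,f_2,d,D$.
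\end{proposition}

\begin{proof}
We may assume that $H$ is large. Take the box of Proposition~\ref{prp:box}, of scale $X$. Let $T=b^w$ be the largest power of $b$ with $T^{100d}\le X$, and put
\[
\lambda_0=\lambda_*-16w,\qquad\lambda_1=\lambda_0-2w .
\]
By the digit of $R_\nu$ \emph{at position} $\lambda\ge1$ we mean $\varepsilon_{\lambda-1}(|R_\nu|)$. It is determined by $|R_\nu|/b^\lambda$ modulo~$1$.
Let $L\equiv\lambda_0\bmod w$ be minimal with $b^L>H^D$. We divide the positions $1,\ldots,L$ of $R_1$ and $R_2$ into $O(1)$ \emph{blocks} $(\nu,\lambda)$, where $\lambda\equiv\lambda_0\bmod w$ and the block consists of the positions of $R_\nu$ in $(\lambda-w,\lambda]$.
A block is \emph{near} if $\nu=1$ and $|\lambda-\lambda_0|\le16w$, and \emph{remote} otherwise. The near blocks cover the positions $(\lambda_*-33w,\lambda_*]$ of $R_1$. Two of them form the \emph{window} $(\lambda_1,\lambda_0]$.

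\emph{Choice of the steps.}
The set $\Gamma$ contains $R_1'/b^{\lambda_*}$. For each remote block $(\nu,\lambda)$ it also contains
\[
\frac{\xi R_1'}{b^{\lambda_0}}+\frac{\xi'R_\nu'}{b^\lambda}\qquad(|\xi|,|\xi'|\le T^{16},\ \xi\ne0).
\]
Call a value of the box \emph{good} if it has a point $n^*\in\mathcal I$ with the following two properties. First, $\gamma(n^*)h_i$ is $X$-generic for all $i$ and all these $O(T^{32})$ polynomials $\gamma$. Second, $n^*$ is at distance at least $C_1H^6$ from the ends of $\mathcal I$ and from the sign changes of $R_1$ and $R_2$, where $C_1$ is a large constant.
By (A1) and (A2), the box is good with probability $1-O(T^{32}/X)$. By (A1) it is thus sufficient to bound the mean of the summand over a good box, which we now fix together with $n^*$.

For each remote block $(\nu,\lambda)$ choose a direction $i$ in which $R_\nu/b^\lambda$ has order $1$. Lemma~\ref{lem:kron} with $\delta=T^{-4}$ gives a step $g=uh_i$, $|u|\le X^4$, with
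\begin{equation}\label{eq:remote}
\norm{\frac{gR_1'(n^*)-b^{\lambda_1}}{b^{\lambda_0}}}\le T^{-4},\qquad\norm{\frac{gR_\nu'(n^*)}{b^\lambda}}\le T^{-4}.
\end{equation}
For all near blocks together we use one further step $g=uh_1$, $|u|\le X^4$. By Lemma~\ref{lem:kron} with $\delta=T^{-35}$ and $\theta'=0$, which applies because $T^{140}\le X$, we can arrange that
\begin{equation}\label{eq:near}
\norm{\frac{gR_1'(n^*)-b^{\lambda_1}}{b^{\lambda_*}}}\le T^{-35}.
\end{equation}
This step also satisfies the first inequality in~\eqref{eq:remote}.

Denote the chosen steps by $g_1,\ldots,g_t$, where now $t$ is their number, so that $2\le t\ll1$. Up to an error $O(T^2/X^2)$, the mean of the summand over the box equals its mean over the points
\begin{equation}\label{eq:final}
n'+z_1g_1+\cdots+z_tg_t\qquad(\bz\in[T^2]^t),
\end{equation}
averaged over all points $n'$ of the box. Fix $n'$ and regard $R_1,R_2$ as polynomials in $\bz$. By (A3), the points~\eqref{eq:final} lie in $\mathcal I$, and neither $R_1$ nor $R_2$ changes sign on them.

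\emph{Behaviour of the digits.}
Let $g_l=uh_i$, and suppose that $S$ has order $1$ in direction $i$. By~\eqref{eq:subst}, every non-linear monomial containing $z_l$ has coefficient $O(1/X)$ modulo $1$ in $S$. The coefficient $g_lS'(n')$ of $z_l$ is congruent to $g_lS'(n^*)+O(1/X)$, because the difference is again an integer combination of the $S[\bj]$ with $|\bj|\ge2$, $j_i\ge1$, with multipliers $O(X^{6d})$.
We apply this to $S=R_1/b^{\lambda_*}$ for all $l$, and to $S=R_\nu/b^\lambda$ for the step belonging to the remote block $(\nu,\lambda)$. Since $T^{33+2d}\le X$, there are two consequences.

First, consider a digit of $R_\nu$ at a position $\lambda$ outside the window, and let $g_l$ be the step belonging to its block. On each line parallel to the $z_l$-axis, $R_\nu/b^\lambda$ is congruent modulo $1$ to a real polynomial in $z_l$ of degree at most $d$ which is $O(1)$ on $[0,T^2]$. For a remote block this follows from~\eqref{eq:remote} on multiplying by a power of $b$ less than $T$. For a near block,~\eqref{eq:near} shows that the coefficient of $z_l$ is $b^{\lambda_1-\lambda}+O(T^{-2})$ modulo $1$, and $b^{\lambda_1-\lambda}$ is an integer or is at most $T^{-2}$.
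A polynomial of degree at most $d$ is monotone on at most $d$ pieces. Hence this digit changes only $O(1)$ times along each such line.

Second, the first inequality in~\eqref{eq:remote} gives
\[
\Bigl\lfloor\frac{|R_1|}{b^{\lambda_1}}\Bigr\rfloor\equiv\pm(z_1+\cdots+z_t)+\lfloor Q(\bz)\rfloor\pmod{T^2},
\]
where $Q$ is a real polynomial of degree at most $d$ that varies by $O(1)$ on $[0,T^2]^t$. So $\lfloor Q\rfloor$ changes $O(1)$ times along every line parallel to an axis.

\emph{Conclusion.}
Factor the matrix products~\eqref{eq:rep} according to the blocks, keeping the window in one piece. The summand becomes a sum of $O(1)$ terms
\[
\phi\bigl(\pm(z_1+\cdots+z_t)+\lfloor Q(\bz)\rfloor\bigr)\,F_1(\bz)\cdots F_t(\bz)\prod_{l\le t}\e(\theta g_lz_l).
\]
Here $\phi$ is an entry of the matrix $M^{(2w)}$ belonging to $f_1$, and $F_l$ is bounded and changes $O(L)$ times along each line parallel to the $z_l$-axis.
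In $F_l$ replace $z_l$ by $T\lfloor z_l/T\rfloor$. In $Q$ do the same with all variables, one at a time. This affects a proportion $O(L/T)$ of all $\bz$.

Now split $[T^2]^t$ into cubes of side $T$. On each cube, $\lfloor Q\rfloor$ has become constant and $F_l$ independent of $z_l$. Since $t\ge2$, each factor $\e(\theta g_lz_l)$ can be absorbed into some $F_{l'}$ with $l'\ne l$. By Proposition~\ref{prp:digital}(i), the mean over~\eqref{eq:final} is $O(T^{-c}+L/T)$. As $\log T\gg\log H$ and $L\ll\log H$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th4}]
A translation does not change the coefficients of degree $d$. So we may assume that $\mathcal B=\{1,\ldots,N\}^m$, and that $N$ is large.
Take $C$ from Lemma~\ref{lem:weyl}, put $\kappa=1/(100(3C+4))$ and $H=\lfloor N^\kappa\rfloor$, and let $B=b^{\lambda_*}$ be the largest power of $b$ not exceeding $N^{1/4}$.
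We shall apply Proposition~\ref{prp:one} in the variable $x_1$, with $2D/\kappa$ in place of $D$.

Let $\gamma$ be one of the polynomials~\eqref{eq:Gamma}, with derivatives taken with respect to $x_1$, and regard it as a polynomial in all variables. Let $a\bx^{\bj}$ be the given term of $R_1$. The monomial $\bx^{\bj}/x_1$ has degree $d-1\ge1$, and its coefficient in $\gamma$ is $j_1a\rho$, where
\[
\rho=\frac\xi B+\frac{\xi''}{b^\lambda}\ne0 .
\]
Here $\xi''=\xi'$ if $\nu=1$, and $\xi''=0$ if $\nu=2$. We claim that
\begin{equation}\label{eq:rho}
\norm{q\rho}\ge B^{-2}\ge N^{-1/2}\qquad(0<|q|\le N^{1/20}).
\end{equation}
Note that $|q\xi|,|q\xi''|\le N^{1/10}=o(B^{1/2})$. If $\lambda\le\lambda_*/2$, then $b^\lambda q\rho$ is not an integer. If $\lambda_*/2<\lambda\le2\lambda_*$, then $0<|q\rho|<1$. In both cases $q\rho$ is a non-integer whose denominator divides $B^2$. If $\lambda>2\lambda_*$, then $1/(2B)\le|q\rho|\le1/2$. This proves~\eqref{eq:rho}.

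Since $dH^{3C+4}N^{1/100}\le N^{1/20}$ and $H^{3C}/N<N^{-1/2}$, Lemma~\ref{lem:weyl} and~\eqref{eq:rho} show that the mean of $\e(q\gamma)$ over $\mathcal B$ has modulus less than $H^{-3}$ for $0<|q|\le H^4$. By~\eqref{eq:fejer}, for each $1\le q\le H$ we have $\norm{q\gamma}<H^{-3}$ only on a proportion $O(H^{-3})$ of $\mathcal B$. So $\gamma(\bx)$ is $H$-generic outside a proportion $O(H^{-2})$ of $\mathcal B$.

There are $O(H^{1/2}\log H)$ choices of $\gamma$. By Markov's inequality,~\eqref{eq:generic} therefore holds for all but a proportion $O(H^{-1/2}\log H)$ of the tuples $(x_2,\ldots,x_m)$. For these tuples we apply Proposition~\ref{prp:one}, and for the others we use the trivial bound.
\end{proof}

\section{Proof of Theorems~\ref{Th1}, \ref{Th2} and~\ref{Th3}}\label{sec:primes}

\begin{proof}[Proof of Theorem~\ref{Th3}]
For $\alpha\in\mathfrak c$ put $F(\alpha)=f(P(\alpha))\e(\ell(\alpha))1_{X\mathcal R}(\alpha)$. Let $U=X^\epsilon$, with $\epsilon>0$ to be chosen. We use subscripts $\le$ and $>$ for restriction to ideals of norm at most $U$ and greater than $U$. Vaughan's identities read
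\begin{align*}
\Lambda_K&=\Lambda_\le+\mu_\le*\log\Nm-\mu_\le*\Lambda_\le*1+\mu_>*(\Lambda_>*1),\\
\mu_K&=2\mu_\le-\mu_\le*\mu_\le*1+\mu_>*(\mu_>*1).
\end{align*}
By the unit theorem, an ideal has $O((\log X)^k)$ generators in $X\mathcal R$. So the first terms contribute $O(UX^{o(1)})$. All coefficients below are $O(X^{o(1)})$ by the divisor bound.

\emph{Sums of type I.}
We show that there is $\eta_1>0$, independent of $\epsilon$ when $\epsilon$ is small, such that
\begin{equation}\label{eq:typeI}
\sum_{0\ne\alpha\in\mathfrak{cd}}F(\alpha)(\log|\Nm\alpha|)^j\ll X^{k-\eta_1}\qquad(j\in\{0,1\},\ \Nm\mathfrak d\le U^2).
\end{equation}
Put $q=\Nm\mathfrak d$ and $N=\lfloor X^{1/2}\rfloor$, so that $qN\le X^{2/3}$. Partition $\mathfrak c\cong\Z^k$ into cubes of side $qN$.
We discard the cubes that meet the boundary of $X\mathcal R$. They contain $O(X^{k-1/3})$ points.
We also discard the cubes in $X\mathcal R$ that contain a point with $|\Nm\alpha|\le X^{k-1/6}$. Such a point has a conjugate of modulus at most $X^{1-1/(6k)}$, so these cubes contain $O(X^{k-1/(6k)})$ points.
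On each remaining cube in $X\mathcal R$, the function $\log|\Nm\alpha|$ is constant up to $O(X^{-1/6})$.

Since $q\mathfrak c\subseteq\mathfrak{cd}$, the points of $\mathfrak{cd}$ in a cube form a disjoint union of sets $\alpha_0+q[N]^k$. The coefficients of highest degree of $R_1(\bx)=P(\alpha_0+q\bx)$ are $O(q^{\deg P})$.
If $\deg P\ge2$ and $\epsilon$ is small, Theorem~\ref{Th4} applies, after renumbering the variables, with $f_2=1$ and $R_2=0$. It saves a power of $N$ that does not depend on $\epsilon$.
If $\deg P=1$, we sum over a variable that occurs in $R_1$. Then $R_1$ runs through a progression of difference $O(q)$, which we detect by additive characters. Proposition~\ref{prp:digital}(ii) bounds this sum by $O((qN)^{1-c})=O(N^{1-c/2})$.
This proves~\eqref{eq:typeI}.

There are $O(U^2)$ ideals $\mathfrak d$. We fix $\epsilon<\eta_1/4$, small enough for the above. Then the sums of type~I contribute $O(X^{k-\eta_1/3})$.

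\emph{Sums of type II.}
It remains to save a power of $X$ in
\[
S=\sum_{\Nm\mathfrak m,\,\Nm\mathfrak n>U}a_{\mathfrak m}a'_{\mathfrak n}\sum_{(\alpha)=\mathfrak{cmn}}F(\alpha).
\]
At the cost of a factor $O(\log X)$ we restrict $\mathfrak m$ to one ideal class and to $\Nm\mathfrak m\asymp Y^k$, where $\min(Y,X/Y)\gg U^{1/k}$.
Fix an integral ideal $\mathfrak b$ in the inverse class. For each $\mathfrak m$, the unit theorem gives a generator $\beta$ of $\mathfrak{mb}$ all of whose conjugates have modulus $\asymp Y$. Then $\alpha=\beta\omega$, where $\omega\in\mathfrak{cb}^{-1}$ has size $O(X/Y)$ and determines $\mathfrak n$. By the Cauchy--Schwarz inequality,
\[
|S|^2\ll X^{o(1)}(X/Y)^k\sum_{\beta,\beta'}\Bigl|\sum_{\omega\in\mathfrak{cb}^{-1}}F(\beta\omega)\overline{F(\beta'\omega)}\Bigr|.
\]
Now put $N=\lfloor U^{1/(2k)}\rfloor$. Choose $\Z$-bases of $\mathfrak b$ and $\mathfrak{cb}^{-1}$, and partition both lattices into cubes of side $N$.
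For given $\beta,\beta'$, the $\omega$-cubes that meet the boundary of $\beta^{-1}X\mathcal R$ or of $\beta'^{-1}X\mathcal R$ contain $O((X/Y)^k/N)$ points. On any other cube the summand vanishes identically or equals
\[
f(P(\beta\omega))\,\overline{f(P(\beta'\omega))}\,\e\bigl(\ell((\beta-\beta')\omega)\bigr).
\]
We take the modulus of the sum of this expression over each $\omega$-cube at distance $O(X/Y)$ from the origin, and we let $\beta,\beta'$ run over all cubes at distance $O(Y)$ from the origin.

The polynomials $R_1=P(\beta\omega)$ and $R_2=P(\beta'\omega)$, in the $3k$ coordinates of $(\omega,\beta,\beta')$, have fixed integer coefficients and degree $2\deg P$. A monomial of this degree in $R_1$ contains a coordinate of $\omega$, which we take as $x_1$. It also contains a coordinate of $\beta$, so it does not occur in $R_2$.
Theorem~\ref{Th4} therefore applies to each product of three cubes, with $f_1=f$, $f_2=\overline f$ and $D=O(1/\epsilon)$. We obtain $|S|^2\ll X^{2k+o(1)}(N^{-\eta}+N^{-1})$, which completes the proof.
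\end{proof}

We pass to Frobenius classes by Deuring's reduction to a cyclic extension, as in~\cite{K,FKT}.

\begin{proposition}\label{prp:cheb}
Let $f$ be a uniform digital sequence, let $P\in\Z[x]$ be non-constant, and let $\mathcal C$ be a conjugacy class of $G$. There is $\eta>0$ such that
\[
\sum_{p\le x,\ \Frob_p=\mathcal C}f(P(p))\ll x^{1-\eta}.
\]
\end{proposition}

\begin{proof}
Take $\sigma\in\mathcal C$, and let $K$ be its fixed field, of degree $k$. For unramified $p$, consider the primes of $K$ of norm $p$ whose Artin symbol in $E/K$ is $\sigma$. Their number is $|G|/(|\mathcal C|\,[E:K])$ if $\Frob_p=\mathcal C$, and $0$ otherwise.
By Artin reciprocity there is an ideal $\mathfrak q$ such that the Artin symbol depends only on the narrow ray class modulo $\mathfrak q$. Prime powers and primes of higher degree contribute $O(x^{1/2}\log x)$ below. By partial summation it is therefore enough to save a power of $x$ in
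\begin{equation}\label{eq:ray}
\sum_{\mathfrak a\in\mathcal A,\ \Nm\mathfrak a\le x}\Lambda_K(\mathfrak a)f(P(\Nm\mathfrak a))
\end{equation}
for each narrow ray class $\mathcal A$.

Fix an integral ideal $\mathfrak c\in\mathcal A^{-1}$. The integral ideals in $\mathcal A$ are the $\alpha\mathfrak c^{-1}$ with $\alpha\in\mathfrak c$ totally positive and $\alpha\equiv1\bmod\mathfrak q$.
The standard fundamental domain for the units~\cite[Chapter~VI, \S3]{L} gives a set $\mathcal R$ as in Theorem~\ref{Th3}, consisting of totally positive points, with the following property. If $X=(x\Nm\mathfrak c)^{1/k}$, the elements $\alpha\in\mathfrak c\cap X\mathcal R$ with $\alpha\equiv1\bmod\mathfrak q$ represent exactly the ideals in~\eqref{eq:ray}, each the same number of times.
The congruence defines a coset of $\mathfrak{cq}$, and its indicator function is a fixed linear combination of functions $\e(\ell(\alpha))$. Finally, $\Nm\alpha/\Nm\mathfrak c$ is a form of degree $k$ with integer coefficients on $\mathfrak c$. So Theorem~\ref{Th3} applies to the polynomial $P(\Nm\alpha/\Nm\mathfrak c)$.
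\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th1}]
Detect the congruence by the sum $m^{-1}\sum_{j\in[m]}\e(j(s_b(P(p))-a)/m)$. The term $j=0$ gives the main term. For $j\ne0$ the sequence $\e(js_b(n)/m)$ is uniform, and Proposition~\ref{prp:cheb} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th2}]
We use the decomposition $a=a_{\mathrm{str}}+a_{\mathrm{uni}}$ of~\cite[Theorem~C]{BKM}, after replacing the base by a suitable power, which we again call $b$.
Here $a_{\mathrm{uni}}$ is uniform, and $a_{\mathrm{str}}$ is a function of three automatic sequences: a periodic one, a forward synchronizing one and a backward synchronizing one. In particular $a_{\mathrm{uni}}$ is automatic, so its contribution is $O(x^{1-\eta})$ by Proposition~\ref{prp:cheb}.

The description of $a_{\mathrm{str}}$ implies that there are an integer $q_0$ and a word $\mathbf w$ with the following property. If $n\ge b^j$ and $\mathbf w$ occurs both among the first $j$ and among the last $j$ digits of $n$, then $a_{\mathrm{str}}(n)$ is determined by the first $j$ digits of $n$ and by $n\bmod q_0b^j$.

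We may assume that $P$ has positive leading coefficient. Fix $\epsilon>0$ and consider the primes in $[\epsilon x,x]$. We show that for large $j$ the word $\mathbf w$ occurs at both ends of $P(p)$, apart from $O(\epsilon\pi(x))$ primes as $x\to\infty$.

The $b$-adic integers whose digits avoid $\mathbf w$ form a null set. Its preimage under $P$ is null too, since near almost every $b$-adic point the map $P$ multiplies Haar measure by a positive constant. By the prime number theorem in progressions, the density of primes for which the last $j$ digits of $P(p)$ avoid $\mathbf w$ thus tends to $0$ as $j\to\infty$.
If the first $j$ digits avoid $\mathbf w$, then $\log_bP(p)$ lies modulo $1$ in a finite union of intervals whose total length tends to $0$ as $j\to\infty$. For large $j$ these $p$ lie in $O_{j,\epsilon}(1)$ intervals of total length at most $\epsilon x$, and the prime number theorem applies.

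Fix such a $j$ and put $q=q_0b^j$. The remaining primes fall into $O_{j,\epsilon}(1)$ sets on which $a_{\mathrm{str}}(P(p))$ is constant. Each set consists of the primes in an interval and in a residue class modulo $q$.
For every Dirichlet character $\psi$ modulo $q$, the product $\chi\psi$ is an irreducible character of $\Gal(E(\e(1/q))/\Q)$ of degree at least $2$, so it has mean zero. By Chebotarev's density theorem, the sum of $\chi(\Frob_p)$ over each of our sets is $o(\pi(x))$. Since $\epsilon$ was arbitrary, the theorem follows.
\end{proof}

\end{document}
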